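\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Pn}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\Ok}{\mathcal O}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\MA}{MA}
\newcommand{\NP}{\mathrm{MA}^{\mathrm{np}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[On Monge-Amp\`ere limits of decreasing sequences]
{On the Monge-Amp\`ere limits of decreasing sequences of plurisubharmonic functions}
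\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an arbitrary plurisubharmonic function on a bounded domain, we determine all measures that are limits of the Monge-Amp\`ere measures of locally bounded plurisubharmonic functions decreasing to it. This answers a question of Bedford. We also solve the corresponding problem on compact K\"ahler manifolds. The limits form a convex set, cut out by lower bounds that come from compactly supported modifications of the function. The proof combines plurisubharmonic envelopes with Brouwer's fixed point theorem. As an application, for functions with analytic singularities we express the set of limits in terms of volumes of cohomology classes and $\varepsilon$-multiplicities.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Bedford and Taylor, \cite{BT1,BT2}, attached to each locally bounded plurisubharmonic (psh) function $u$ on a domain $\Omega\subset\C^n$ a positive measure $(dd^cu)^n$, and proved that
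\begin{equation}\label{monotone}
(dd^cu_j)^n\to(dd^cu)^n
\end{equation}
whenever $u_j$ are psh functions decreasing to $u$. We normalize $d^c$ so that $dd^c\log|z_1|^2=[z_1=0]$. All measures are positive, and their convergence is tested against continuous functions with compact support.

Demailly, \cite{Dem}, extended \eqref{monotone} to certain unbounded functions. Cegrell, \cite{C2}, and B\l ocki, \cite{B1}, identified the largest class $\D$ of psh functions for which it persists. Membership in $\D$ is a local property. For an arbitrary psh function $u$, let $Z(u)$ be the closed set of points that have no neighborhood in which $u$ belongs to $\D$. Near $Z(u)$ the limit in \eqref{monotone} may depend on the sequence, and it need not exist, \cite{C1,B1}. Bedford, \cite[p.~69]{Be}, asked what can be said about the cluster points of $(dd^cu_j)^n$ for general $u$; this is Question~1 in the problem list \cite{DGZ}. We write $\M(u)$ for the set of Radon measures that are limits of $(dd^cu_j)^n$ for some sequence of locally bounded psh functions $u_j$ on $\Omega$ decreasing to $u$.

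\smallskip

Particular elements of $\M(u)$ have been studied in detail. Assume that $u$ has \emph{analytic singularities}, by which we mean that there are a constant $c>0$ and a coherent ideal sheaf $\J$ such that locally
\begin{equation}\label{analytic}
u=c\log|f|^2+O(1),
\end{equation}
where the tuple $f$ generates $\J$. Andersson and Wulcan, \cite{AW}, defined a generalized product $(dd^cu)^n$, and by \cite{ABW} it is the limit obtained from $u_j=\max(u,-j)$ and from similar convex truncations. B\l ocki, \cite{B2}, computed the limits for truncations twisted by a smooth function. L\"ark\"ang, Sera, and Wulcan, \cite{LSW}, obtained the mixed products of \cite{LRSW} by truncating the factors at levels that tend to $-\infty$ at very different speeds. Andersson, Witt Nystr\"om, and Wulcan, \cite{AWW}, extended the results of \cite{ABW,B2} to functions of finite non-pluripolar energy. Each of these results follows one way of regularizing, and none of them says which measures are impossible as limits.

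\medskip

The purpose of this paper is to determine $\M(u)$, with no assumption on $u$. The answer involves the non-pluripolar measure of \cite{BT3,BEGZ},
\begin{equation}\label{np}
\NP(v)=\lim_{t\to\infty}\one_{\{v>-t\}}\big(dd^c\max(v,-t)\big)^n .
\end{equation}
This increasing limit is a Borel measure for every psh function $v$, though possibly not a locally finite one.

\begin{df}\label{filling}
Let $U\subset\Omega$ be open. A \emph{filling} of $u$ in $U$ is a psh function $v\geq u$ on $\Omega$ that equals $u$ outside a compact subset of $U$. The \emph{forced mass} of $u$ on $U$, and on a compact set $K$, is
\[
m_u(U)=\sup\{\NP(v)(U):\ v\text{ is a filling of }u\text{ in }U\},\qquad
m_u(K)=\inf_{U\supset K}m_u(U).
\]
\end{df}

\begin{ex}
Let $n\geq2$ and $0\in\Omega$. If $u=\log|z|^2$, then $\max(u,-t)$ is a filling in any given neighborhood of $0$ for large $t$, and $m_u(\{0\})=1$. If $u=\log|z_1|^2$, the maximum principle on lines $z_1=\text{const}$ shows that $u$ is its only filling, so $m_u=0$.
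\end{ex}

Our main result is that the forced mass is the only obstruction on $Z(u)$.

\begin{thm}\label{local}
Let $u$ be a psh function on a bounded domain $\Omega\subset\C^n$. A Radon measure $\mu$ on $\Omega$ belongs to $\M(u)$ if and only if
\begin{enumerate}
\item[(i)] $\mu(K)\geq m_u(K)$ for every compact set $K\subset\Omega$, and
\item[(ii)] $\mu=(dd^cu)^n$ in $\Omega\setminus Z(u)$.
\end{enumerate}
\end{thm}

In particular $\M(u)$ is closed and convex, and it is stable under adding any Radon measure supported in $Z(u)$. If $u$ is bounded from above, the approximants that we construct are bounded. The case $\mu=0$ is essentially Sadullaev's characterization of maximal psh functions, \cite{Sa}.

\medskip

Next, let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and let $\ph$ be an $\omega$-psh function. We define $\M(\ph)$, $\NP$, and $m_\ph$ as above, using $\omega$-psh functions and the operator $(\omega+dd^c\,\cdot\,)^n$. Now the total mass is fixed, and this replaces condition (ii).

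\begin{thm}\label{global}
Let $\ph$ be an $\omega$-psh function on $X$. A Radon measure $\mu$ on $X$ belongs to $\M(\ph)$ if and only if
\begin{enumerate}
\item[(i)] $\mu(K)\geq m_\ph(K)$ for every compact set $K\subset X$, and
\item[(ii)] $\mu(X)=\int_X\omega^n$.
\end{enumerate}
\end{thm}

Both theorems follow from Theorem~\ref{cluster} below, which also shows that every non-empty closed subset of $\M$ is the full set of cluster points of a single decreasing sequence. The lower bounds (i) are sharp, and in fact simultaneously sharp along nested sets.

\begin{prop}\label{choquet}
In either setting, $\M(\ph)$ is non-empty if and only if $m_\ph(K)<\infty$ for all compact sets $K$. In that case, for every continuous function $H\geq0$ with compact support,
\begin{equation}\label{choq}
\min_{\mu\in\M(\ph)}\int H\,d\mu=\int_0^\infty m_\ph(\{H\geq s\})\,ds .
\end{equation}
\end{prop}

For analytic singularities the forced mass can be computed. On a compact manifold, (i) reduces to finitely many inequalities involving volumes of cohomology classes, see Corollary~\ref{volumes}. In a domain, there turns out to be a smallest limit.

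\begin{thm}\label{epsilon}
Let $u$ be a psh function with analytic singularities on a bounded domain $\Omega$, and let $Z$ be the union of the positive-dimensional components of the zero set of $\J$. Then the numbers $e_x=m_u(\{x\})$ vanish outside a discrete set, and $\M(u)$ consists precisely of the measures
\[
\NP(u)+\sum_xe_x\delta_x+\nu,
\]
where $\nu$ is any Radon measure supported in $Z$. If $u=\log|f|^2$ and $f$ is a tuple of polynomials, then
\begin{equation}\label{epsformula}
e_x=\lim_{k\to\infty}\frac{n!}{k^n}\dim H^0_{\mathfrak m}\big(\Ok_x/\overline{\J_x^k}\big),
\end{equation}
where $\mathfrak m$ is the maximal ideal of $\Ok_x$ and the bar denotes integral closure.
\end{thm}

The right-hand side of \eqref{epsformula} is the $\varepsilon$-multiplicity of $\J_x$, see \cite{UV,F}, which can be irrational, \cite{CHST}. By contrast, the regularization $\max(u,-j)$ puts an integer mass at $x$, namely the top Segre number of $\J_x$, \cite{AW,ABW}.

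\begin{remark}
Bedford also asked about the cluster points when $u$ is bounded and $u_j\to u$ only in $L^1_{\mathrm{loc}}$, \cite[Question~2]{DGZ}. That question was recently answered on large classes of domains by Qin, \cite{Q}, who showed that every Radon measure occurs. For decreasing sequences there are constraints, and the main difficulty is to realize every measure that respects them.
\end{remark}

\medskip

Section~\ref{sec:fillings} collects the background and shows that the conditions in Theorems~\ref{local} and~\ref{global} are necessary. In Section~\ref{sec:envelopes} we regularize $\ph$ by truncating it at a level that varies from point to point and taking an envelope. Roughly speaking, mass then moves to where the truncation is deepest, as far as the forced mass permits; this already gives Proposition~\ref{choquet}. In Section~\ref{sec:main} we use Brouwer's theorem to choose the level so as to approximate a prescribed measure. Section~\ref{sec:analytic} contains the application to analytic singularities.

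\section{Non-pluripolar measures and fillings}\label{sec:fillings}

We treat the two settings together. In the \emph{local case} $X=\Omega$ is a bounded domain and $\omega=0$; in the \emph{compact case} $(X,\omega)$ is a compact K\"ahler manifold. We fix an $\omega$-psh function $\ph\not\equiv-\infty$ and write $m=m_\ph$. For locally bounded $\omega$-psh $v$ we put $\MA(v)=(\omega+dd^cv)^n$.

We recall some facts from \cite{BT2,BT3}. Let $v,w$, and $v_j$ be locally bounded $\omega$-psh functions. The operator $\MA$ is local in the plurifine topology. Thus $\MA(v)=\MA(w)$ on any set $\{\psi>\psi'\}$, with $\psi,\psi'$ $\omega$-psh, on which $v=w$. If $v_j\to v$ uniformly, then $\MA(v_j)\to\MA(v)$. If $v_j\to v$ monotonically, then
\begin{equation}\label{quasi}
\int b\,\MA(v_j)\to\int b\,\MA(v)
\end{equation}
for every bounded quasi-continuous function $b$ with compact support. Functions that are $\omega$-psh are quasi-continuous.

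If $v\leq w$, locality gives $\MA(\max(v+\epsilon,w))\geq\one_{\{v=w\}}\MA(v)$. Letting $\epsilon\to0$ we get Demailly's inequality
\begin{equation}\label{touch}
\MA(w)\geq\one_{\{v=w\}}\MA(v)\qquad\text{if }v\leq w .
\end{equation}
Finally, by Stokes' theorem,
\begin{equation}\label{stokes}
\MA(v)(K)=\MA(w)(K)\qquad\text{if $v=w$ outside the compact set $K$.}
\end{equation}

The first part of the next lemma is well known, cf.\ \cite{BEGZ,AWW}.

\begin{lma}\label{semi}
Let $\psi_j$ be a monotone sequence of $\omega$-psh functions converging pointwise to an $\omega$-psh function $\psi$.
\begin{enumerate}
\item[(a)] If $\chi\geq0$ is continuous with compact support, then
$\liminf\int\chi\,\NP(\psi_j)\geq\int\chi\,\NP(\psi)$.
\item[(b)] If the $\psi_j$ are locally bounded and decreasing, $K$ is compact, and $L\in\R$, then
\[
\limsup\MA(\psi_j)\big(K\cap\{\psi_j\geq-L\}\big)\leq\NP(\psi)(K).
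\]
\end{enumerate}
\end{lma}

\begin{proof}
Let $\beta(s)=\min(1,\max(0,s+L+1))$, $w_j=\max(\psi_j,-L-1)$, and $w=\max(\psi,-L-1)$. By locality, $\NP(\psi_j)=\MA(w_j)$ where $\beta(\psi_j)>0$, and similarly for $\psi$.

For (a), let $b_i=\beta(\min(\psi_i,\psi))$. If $j\geq i$, then $b_i\leq\beta(\psi_j)$, so by \eqref{quasi},
\[
\int\chi\,\NP(\psi_j)\geq\int\chi b_i\MA(w_j)\to\int\chi b_i\,\NP(\psi).
\]
Now let $i\to\infty$ and then $L\to\infty$.

For (b), take a continuous compactly supported $\chi\geq\one_K$. If $j\geq i$, the mass in question is at most $\int\chi\beta(\psi_i)\MA(w_j)$, which tends to $\int\chi\beta(\psi_i)\MA(w)$. Letting $i\to\infty$ and $\chi\downarrow\one_K$, we get the bound $\int_K\beta(\psi)\MA(w)\leq\NP(\psi)(K)$.
\end{proof}

\begin{prop}\label{necessary}
Every $\mu\in\M(\ph)$ satisfies conditions {\rm(i)} and {\rm(ii)} in Theorem~\ref{local} or~\ref{global}, respectively.
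\end{prop}

\begin{proof}
Condition (ii) is \eqref{monotone} for the class $\D$ in the local case, and Stokes' theorem in the compact case.

Let $\ph_j\downarrow\ph$ with $\MA(\ph_j)\to\mu$. Let $v$ be a filling in $U$, equal to $\ph$ outside the compact set $K_0\subset U$. The functions $v_j=\max(v,\ph_j)$ are locally bounded, decrease to $v$, and equal $\ph_j$ outside $K_0$. Let $0\leq\chi\leq1$ be continuous with compact support in $U$ and equal to $1$ on $K_0$. By \eqref{stokes} and Lemma~\ref{semi}(a),
\[
\mu(U)\geq\lim\int\chi\MA(\ph_j)=\lim\int\chi\MA(v_j)\geq\int\chi\,\NP(v).
\]
Taking the supremum over $\chi$ and $v$ gives $\mu(U)\geq m(U)$, and (i) follows since $\mu$ is outer regular.
\end{proof}

\section{Envelopes}\label{sec:envelopes}

By a \emph{depth function} we mean a bounded continuous function $g\colon X\to\R$. For such a function let
\[
f_g=\max(\ph,-g),\qquad P_g=\sup\{v:\ v\text{ is $\omega$-psh and }v\leq f_g\},\qquad\nu_g=\MA(P_g).
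\]
Since $f_g$ is upper semicontinuous, $P_g$ is $\omega$-psh. Moreover,
\begin{equation}\label{sandwich}
\max(\ph,-\sup g)\leq P_g\leq f_g\leq\max(\ph,-\inf g).
\end{equation}
Consequently $P_{g_j}$ decreases to $\ph$ as soon as
\begin{equation}\label{nested}
\inf g_{j}\geq\max(j,\sup g_{j-1})\quad\text{for all }j.
\end{equation}
Clearly $|P_g-P_{g'}|\leq\sup|g-g'|$, so $\nu_g$ depends continuously on $g$ in the sup norm.

\begin{lma}\label{contact}
The measure $\nu_g$ is supported in the set $\{P_g\geq-g\}$, on which $P_g=f_g$. If $g\leq g'$, then $\nu_{g'}\leq\nu_g$ on the set $\{g=g'\}$.
\end{lma}

\begin{proof}
Assume that $P_g(x)<-g(x)$, and let $\rho$ be a potential of $\omega$ near $x$. There are a constant $c$ and a small ball $B\ni x$ such that $P_g+\rho<c<-g+\rho$ on $\overline B$. By balayage, \cite[Proposition~9.1]{BT2}, there is an $\omega$-psh function $w\geq P_g$ with $w=P_g$ outside $B$ and $\MA(w)=0$ in $B$. The maximum principle gives $w+\rho\leq c$ in $B$. Hence $w\leq f_g$, so $w=P_g$ and $\nu_g(B)=0$. At points where $P_g\geq-g$ we have $P_g=f_g$, since $P_g\geq\ph$.

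If $g\leq g'$, then $P_{g'}\leq P_g$. On $\{g=g'\}\cap\supp\nu_{g'}$ we have $P_{g'}=f_{g'}=f_g\geq P_g$, so the two envelopes agree there. The last claim now follows from \eqref{touch}.
\end{proof}

The next lemma says that if the depth increases fast enough outside each member of a chain of compact sets, then each member keeps little more than its forced mass. The successive choice of the constants $k_j$ plays the same role as the admissible paths in \cite{LSW}. We need a version with parameters.

\begin{lma}\label{chain}
Let $A$ be a compact metric space and $S\subset X$ a compact set. For $j=0,\dots,r$, let $h_{a,j}\geq0$ be depth functions that depend continuously on $a\in A$ in the sup norm, and whose zero sets $K_{a,j}$ satisfy
\[
K_{a,0}\subset\dots\subset K_{a,r}\subset S .
\]
Let $b_j$ be lower semicontinuous functions on $A$ with $b_j(a)>m(K_{a,j})$, and let $t\in\R$. Then there are constants $k_j>0$ such that $g_a=t+\sum_jk_jh_{a,j}$ satisfies
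\begin{equation}\label{chainbound}
\nu_{g_a}(K_{a,j})<b_j(a)\qquad\text{for all $a$ and $j$.}
\end{equation}
\end{lma}

\begin{proof}
Assume that $k_0,\dots,k_{j-1}$ have been chosen. Let
\[
g_a^k=t+\sum_{i<j}k_ih_{a,i}+kh_{a,j},\qquad\Phi_k(a)=\nu_{g_a^k}(K_{a,j}).
\]
By Lemma~\ref{contact}, $\Phi_k(a)$ is decreasing in $k$.

Fix $a$ and write $K=K_{a,j}$. As $k\to\infty$, $P_{g_a^k}$ decreases to an $\omega$-psh function $v\geq\ph$. Outside $K$ we have $g_a^k\to\infty$, so $v=\ph$ there. Thus $v$ is a filling in every neighborhood of $K$, and $\NP(v)(K)\leq m(K)$. On $K$ the functions $g_a^k$ are bounded by a constant $L$ independent of $k$. By Lemma~\ref{contact}, the restriction of $\nu_{g_a^k}$ to $K$ is therefore carried by $\{P_{g_a^k}\geq-L\}$. Lemma~\ref{semi}(b) now gives
\begin{equation}\label{pointwise}
\lim_{k\to\infty}\Phi_k(a)\leq m(K_{a,j})<b_j(a).
\end{equation}

Each $\Phi_k$ is upper semicontinuous. Indeed, let $a'\to a$ and $\epsilon>0$. Then $\nu_{g_{a'}^k}\to\nu_{g_a^k}$, and eventually $K_{a',j}$ lies in the compact set $S\cap\{h_{a,j}\leq\epsilon\}$. These sets decrease to $K_{a,j}$ as $\epsilon\to0$.

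The sets $\{\Phi_k\geq b_j\}$ are thus compact and decreasing in $k$, and by \eqref{pointwise} their intersection is empty. Choose $k_j$ so that $\Phi_{k_j}<b_j$ on $A$. The terms $k_ih_{a,i}$ with $i>j$ vanish on $K_{a,j}$, so by Lemma~\ref{contact} adding them preserves this inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{choquet}]
If $\mu\in\M(\ph)$, then by Proposition~\ref{necessary} $m$ is finite on compact sets, and $\int H\,d\mu$ is at least the right-hand side of \eqref{choq}.

Conversely, assume that $m$ is finite on compact sets. Choose compact sets $S_1\subset S_2\subset\cdots$ whose interiors cover $X$, with $\supp H\subset S_1$. For each $l\geq1$, apply Lemma~\ref{chain}, with $A$ a point, to the chain formed by the non-empty sets $\{H\geq j/l\}$, $j\geq1$, followed by $S_1,\dots,S_l$; as the functions $h$ we take the distances to these sets. We obtain depth functions $g_l$ that satisfy \eqref{nested} and
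\[
\nu_{g_l}(K)<m(K)+1/l
\]
for each set $K$ in the $l$th chain. The measures $\nu_{g_l}$ are locally uniformly bounded, so a subsequence converges to some $\mu\in\M(\ph)$. Since $lH\leq\one_{S_1}+\sum_{j\geq1}\one_{\{H\geq j/l\}}$,
\[
\int H\,d\nu_{g_l}\leq\int_0^\infty m(\{H\geq s\})\,ds+\frac{m(S_1)+1+\sup H}{l}.
\]
Hence $\mu$ gives equality in \eqref{choq}.
\end{proof}

\begin{remark}
Assume that $\M(\ph)\neq\emptyset$. Approximating $\one_K$ from above in \eqref{choq} shows that $m(K)=\inf_{\mu\in\M(\ph)}\mu(K)$. Approximating $\one_K+\one_{K'}$ in the same way gives
\[
m(K)+m(K')\leq m(K\cup K')+m(K\cap K').
\]
In the compact case, Theorem~\ref{global} thus says that $\M(\ph)$ is the core of a convex game in the sense of Shapley, \cite{Sh}. The inequality is related to the diamond inequality for non-pluripolar masses in \cite{DDL}.
\end{remark}

In the local case we must also be able to attract arbitrarily much mass to $Z(\ph)$. We use two results from \cite{C2,B1}. First, a psh function that is larger than a function in $\D$ is in $\D$. Second, assume that $h_k$ is a decreasing sequence of bounded psh functions on a ball that tend to $0$ at the boundary and have uniformly bounded total Monge-Amp\`ere masses; then $\lim h_k$ is in $\D$.

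\begin{lma}\label{deep}
In the local case, let $W\Subset\Omega$ be a ball that meets $Z(\ph)$, and let $L_0,N>0$. There is an $L$ such that $\nu_g(K)\geq N$ whenever $K\subset\Omega$ is compact and $g$ is a depth function with $g\geq L$ on $W$ and $g\leq L_0$ outside $K$.
\end{lma}

\begin{proof}
Let $B$ be a ball containing $\overline\Omega$. If $F$ is bounded and upper semicontinuous on $B$, let $Q(F)$ be the largest psh function on $B$ below $F$. If $F\leq0$ has compact support, then $Q(F)$ is bounded and tends to $0$ at $\partial B$.

Let $F^L$ be equal to $\min(\max(\ph,-L)+L_0,0)$ on $W$ and to $0$ on $B\setminus W$. The functions $h^L=Q(F^L)$ decrease with $L$, and their limit is at most $\ph+L_0$ on $W$. If their total masses were bounded, $\ph$ would belong to $\D$ in $W$, contrary to assumption. So we can fix $L$ with $\int_B\MA(h^L)\geq N$.

Given $g$ and $K$, let $F=\min(f_g+L_0,0)$. This function vanishes outside $K$, and we extend it by $0$ to $B$. Put $h=Q(F)$. Since $F\leq F^L$ we have $h\leq h^L$, and the comparison principle gives $\int_B\MA(h)\geq N$. In particular $h\not\equiv0$, so $h<0$.

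The measure $\MA(h)$ is carried by $\{h=F\}$; this is standard, cf.\ \cite{GLZ}, but we recall the argument. Take continuous bounded functions $F_l\downarrow F$. Then $h_l=Q(F_l)$ decreases to $h$, and $\MA(h_l)=0$ on $\{h_l<F_l\}$ by balayage. Hence $(F-h_i)^+\MA(h_l)=0$ for $l\geq i$. Since $F$ is quasi-continuous, we can let $l\to\infty$ by \eqref{quasi}, and then let $i\to\infty$.

On $\Omega$ we have $h-L_0\leq f_g$, and thus $h-L_0\leq P_g$. A point where $h=F$ has $F<0$, so it lies in $K$ and satisfies $h-L_0=f_g\geq P_g$. By \eqref{touch}, $\nu_g(K)\geq\int_B\MA(h)\geq N$.
\end{proof}

\section{Regularizations with prescribed limits}\label{sec:main}

Let $\mathcal N(\ph)$ be the set of Radon measures that satisfy (i) and (ii) in Theorem~\ref{local} in the local case, and in Theorem~\ref{global} in the compact case. By Proposition~\ref{necessary}, $\M(\ph)\subset\mathcal N(\ph)$. The reverse inclusion, and hence both theorems, follows by taking $\mathcal F=\{\mu\}$ in the next result.

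\begin{thm}\label{cluster}
Let $\mathcal F$ be a non-empty closed subset of $\mathcal N(\ph)$. There are locally bounded $\omega$-psh functions $\ph_j$ decreasing to $\ph$, with $\ph_j=\ph$ on $\{\ph\geq-j\}$, such that the set of cluster points of $\MA(\ph_j)$ is exactly $\mathcal F$. If $\mathcal F=\{\mu\}$, they can be chosen so that $\MA(\ph_j)\to\mu$.
\end{thm}

The main step is to match finitely many integrals.

\begin{prop}\label{finite}
Let $\mu\in\mathcal N(\ph)$, let $\chi_1,\dots,\chi_N$ be real continuous functions with compact support, and let $t,\epsilon>0$. There is a depth function $g\geq t$ such that
\[
\Big|\int\chi_i\,d\nu_g-\int\chi_i\,d\mu\Big|\leq\epsilon,\qquad i=1,\dots,N.
\]
\end{prop}

\begin{proof}
We may assume that $\sum\chi_i^2\leq1/4$. Let $A$ be the closed unit ball in $\R^N$. In the local case, let $S$ be a compact set containing the supports of the $\chi_i$, and put $G_a=\sum a_i\chi_i$ for $a\in A$. In the compact case, let $S=X$ and $G_a=\sum a_i\chi_i-1/2$. In both cases $|G_a|\leq1$, and in the compact case $G_a\leq0$. We write $G_a^\pm=\max(\pm G_a,0)$.

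Fix an integer $r\geq1$, and let $\delta=1/r$ and $\eta=6\delta(\mu(S)+1)$. We will construct depth functions $\gamma_a\geq t$, depending continuously on $a\in A$, such that
\begin{equation}\label{outward}
\int G_a\,d\nu_{\gamma_a}\geq\int G_a\,d\mu-\eta\qquad\text{for all }a\in A.
\end{equation}
This implies the proposition. Indeed, the map $V\colon A\to\R^N$ with components
\[
V_i(a)=\int\chi_i\,d\nu_{\gamma_a}-\int\chi_i\,d\mu
\]
is continuous, and \eqref{outward} says that $\langle a,V(a)\rangle\geq-\eta$; in the compact case we use here that $\nu_{\gamma_a}$ and $\mu$ have the same total mass. Thus the vector field $V(a)+2\eta a$ points outwards along $\partial A$. By Brouwer's theorem it vanishes at some $a\in A$, and there $|V(a)|\leq2\eta$. This is at most $\epsilon$ if $r$ is large.

\smallskip
\emph{Step 1: the choice of $t$.} This step concerns only the local case. Write $Z=Z(\ph)$. Choose $0<\tau<\dist(S,\partial\Omega)$ such that
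\begin{equation}\label{equi}
|G_a(x)-G_a(y)|\leq\delta\quad\text{if }|x-y|\leq2\tau\text{ and }a\in A .
\end{equation}
Let $A'$ be the compact set of $a\in A$ such that $G_a\leq3\delta$ on $Z$. For $a\in A'$ the functions $(G_a-4\delta)^+$ are supported in $\{x\in S:\dist(x,Z)\geq\tau\}$, which is a compact subset of $\Omega\setminus Z$. After increasing $t$ we may assume that
\begin{equation}\label{regular}
\Big|\int(G_a-4\delta)^+\,d\nu_g-\int(G_a-4\delta)^+\,d\mu\Big|\leq\delta
\end{equation}
for all $a\in A'$ and all depth functions $g\geq t$. Otherwise \eqref{regular} would fail for some $a_j\to a$ in $A'$ and some $g_j$ satisfying \eqref{nested}. This is impossible, since then $P_{g_j}\downarrow\ph$, so that $\nu_{g_j}\to(dd^c\ph)^n=\mu$ in $\Omega\setminus Z$.

\smallskip
\emph{Step 2: the negative part of $G_a$.} For $j=0,\dots,r$ let $\sigma_j=-1+j\delta$, and define
\[
h_{a,j}=(G_a-\sigma_j)^++\dist(\cdot,S),\qquad
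b_j(a)=\mu\big(S\cap\{G_a<\sigma_j+\delta\}\big)+\delta .
\]
The zero set of $h_{a,j}$ is $K_{a,j}=S\cap\{G_a\leq\sigma_j\}$. The function $b_j$ is lower semicontinuous by Fatou's lemma, and condition (i) gives $b_j(a)>\mu(K_{a,j})\geq m(K_{a,j})$. Lemma~\ref{chain} therefore provides a continuous family $g_a\geq t$ that satisfies \eqref{chainbound}.

Let $g\geq g_a$ be any depth function that equals $g_a$ on $\{G_a\leq0\}$. By Lemma~\ref{contact}, $\nu_g(K_{a,j})<b_j(a)$ for all $j$. On $S$ we have
\[
G_a^-\leq\delta\sum_{j=0}^r\one_{K_{a,j}},\qquad
\delta\sum_{j=0}^r\one_{\{G_a<\sigma_j+\delta\}}\leq G_a^-+2\delta .
\]
Hence
\begin{equation}\label{negative}
\int G_a^-\,d\nu_g\leq\delta\sum_{j=0}^rb_j(a)\leq\int G_a^-\,d\mu+2\delta(\mu(S)+1).
\end{equation}
In the compact case $G_a=-G_a^-$, so \eqref{outward} holds with $\gamma_a=g_a$ and the proof is complete.

\smallskip
\emph{Step 3: the positive part of $G_a$.} In the local case we put
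\[
\gamma_a=g_a+k(G_a-\delta)^+,
\]
with $k>0$ to be chosen. Then \eqref{negative} holds for $g=\gamma_a$. Let $L_0=\sup_a\sup_\Omega g_a$, so that $\gamma_a\leq L_0$ outside the compact set $\{G_a\geq\delta\}$. Cover $Z\cap S$ by finitely many balls $W_l$ of radius $\tau$ with centers in $Z\cap S$. Choose $k$ so that $k\delta$ exceeds, for each $l$, the constant $L$ that Lemma~\ref{deep} gives for $W_l$, $L_0$, and the mass $(\mu(S)+1)/\delta$.

If $a\notin A'$, then $G_a(p)>3\delta$ for some $p\in Z$, and $p$ lies in some $W_l$. By \eqref{equi}, $G_a\geq2\delta$ on $W_l$, so $\gamma_a\geq k\delta$ there. Lemma~\ref{deep} yields
\[
\int G_a^+\,d\nu_{\gamma_a}\geq\delta\,\nu_{\gamma_a}(\{G_a\geq\delta\})\geq\mu(S)\geq\int G_a^+\,d\mu .
\]
If $a\in A'$, then by \eqref{regular},
\[
\int G_a^+\,d\nu_{\gamma_a}\geq\int(G_a-4\delta)^+\,d\mu-\delta\geq\int G_a^+\,d\mu-4\delta\mu(S)-\delta .
\]
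In either case, subtracting \eqref{negative} gives \eqref{outward}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cluster}]
The space of Radon measures on $X$ is separable and metrizable. Choose a countable dense subset of $\mathcal F$, and a sequence $\mu_j$ in it that takes each value infinitely often. The set of cluster points of $\mu_j$ is $\mathcal F$. Choose also continuous compactly supported functions $\chi_i$, $i\geq1$, such that a sequence of Radon measures converges to a given Radon measure if and only if the integrals of each $\chi_i$ do.

By Proposition~\ref{finite} we can successively find depth functions $g_j$ that satisfy \eqref{nested} and
\[
\Big|\int\chi_i\,d\nu_{g_j}-\int\chi_i\,d\mu_j\Big|\leq1/j,\qquad i\leq j .
\]
Then a subsequence of $\nu_{g_j}$ converges if and only if the corresponding subsequence of $\mu_j$ does, and the limits agree. By \eqref{sandwich}, the functions $\ph_j=P_{g_j}$ have the required properties.
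\end{proof}

\begin{remark}
In the compact case one gets the same set $\M(\ph)$ by using only smooth approximants. Indeed, by \cite{BK} each $\ph_j$ is a decreasing limit of smooth $\omega$-psh functions $\ph_{j,l}$. Suppose that $\psi_{j-1}\geq\ph_{j-1}+2^{-j+1}$ is continuous. By compactness, $\psi_j=\ph_{j,l}+2^{-j}$ is smaller than $\psi_{j-1}$ for large $l$. If $l$ is chosen large enough at each stage, then $\psi_j\downarrow\ph$, and $\MA(\psi_j)$ has the same limit as $\MA(\ph_j)$.
\end{remark}

\begin{remark}
Our results concern the top degree power of a single function, and the answer for mixed products must have a different form. Let $n=3$ and $u=\log|z_1|^2$. The limits of $(dd^cu_j)^2\wedge dd^c|z|^2$, for $u_j\downarrow u$, are trace measures of closed positive currents of bidimension $(1,1)$, so they have no atoms. Yet by \cite[Theorem~1.5]{AWW} they include all positive multiples of $[z_1=0]\wedge(dd^c|z|^2)^2$. We do not know how to describe all limits of mixed products.
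\end{remark}

\section{Functions with analytic singularities}\label{sec:analytic}

We first consider the compact case. Write $\vol(\psi)=\int_X\NP(\psi)$. By \cite{BEGZ,WN}, the non-pluripolar mass of a closed positive $(1,1)$-current in a fixed class does not decrease when its potential becomes less singular; thus $\vol(\psi)\leq\vol(\psi')$ if $\psi\leq\psi'+O(1)$. The largest mass in a pseudoeffective class $\alpha$ is attained by the currents with minimal singularities, and is denoted by $\vol(\alpha)$. The mass is unchanged under pullback by a modification and under removal of divisorial components.

If $v$ is a filling of $\ph$ in $U$, then $\NP(v)=\NP(\ph)$ outside $U$. Therefore
\begin{equation}\label{split}
m_\ph(K)=\NP(\ph)(K)+s(K),\qquad s(K)=\inf_{U\supset K}\sup_v\big(\vol(v)-\vol(\ph)\big),
\end{equation}
where $v$ runs over the fillings in $U$. If $\ph'-\ph$ is bounded and $C$ is large, then $\max(\ph',v-C)$ is a filling of $\ph'$ in $U$ that differs from $v$ by a bounded function. Thus $s$, and by Theorem~\ref{global} also the set $\M(\ph)-\NP(\ph)$, depends only on the singularity type of $\ph$.

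Now assume that there is a modification $\pi\colon X'\to X$, with $X'$ K\"ahler, such that
\[
\pi^*(\omega+dd^c\ph)=[D]+R,\qquad D=\sum a_iE_i,
\]
where the $E_i$ are distinct prime divisors, $a_i>0$, and $R$ is a closed positive current with locally bounded potentials. By Hironaka's theorem this holds if $\ph$ has analytic singularities. Let $\alpha$ be the class of $\pi^*\omega$, and for compact $K\subset X$ let $D_K$ be the sum of the terms $a_iE_i$ for which $\pi(E_i)\not\subset K$.

\begin{cor}\label{volumes}
In this situation,
\begin{equation}\label{volformula}
s(K)=\vol(\alpha-D_K)-\vol(\alpha-D).
\end{equation}
The set $\M(\ph)$ consists of the measures $\NP(\ph)+\nu$, where $\nu\geq0$ has total mass $\int_X\omega^n-\vol(\alpha-D)$ and satisfies $\nu(Y)\geq s(Y)$ for each union $Y$ of some of the sets $\pi(E_i)$.
\end{cor}

\begin{proof}
Since $R$ has bounded potentials, $\vol(\ph)=\vol(\alpha-D)$. Let $U\supset K$ be an open set so small that it contains no $\pi(E_i)$ with $E_i$ in $D_K$. A filling $v$ in $U$ agrees with $\ph$ near some point of each such $\pi(E_i)$. By Siu's decomposition theorem, $\pi^*(\omega+dd^cv)\geq[D_K]$, and hence $\vol(v)\leq\vol(\alpha-D_K)$.

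Conversely, let $T$ be a current with minimal singularities in $\alpha-D_K$. Then $[D_K]+T=\pi^*(\omega+dd^cw)$ for some $\omega$-psh function $w$. The support of $D-D_K$ lies in $\pi^{-1}(K)$, so $w-\ph$ is bounded from above outside any neighborhood of $K$. For large $C$ the function $v=\max(\ph,w-C)$ is thus a filling in $U$, and $\vol(v)\geq\vol(w)=\vol(\alpha-D_K)$. This proves \eqref{volformula}.

If $Y$ is the union of the sets $\pi(E_i)$ contained in $K$, then $Y\subset K$ and $s(Y)=s(K)$. The last statement therefore follows from \eqref{split} and Theorem~\ref{global}.
\end{proof}

\begin{ex}
On $\Pn^n$ with the Fubini-Study form of mass $1$, let $\omega+dd^c\ph=\sum a_i[H_i]$, where the $H_i$ are distinct hyperplanes and $\sum a_i=1$. Then $\M(\ph)$ consists of the probability measures $\mu$ such that
\[
\mu\Big(\bigcup_{i\in I}H_i\Big)\geq\Big(\sum_{i\in I}a_i\Big)^n
\]
for every set of indices $I$. The regularization $\max(\ph,-j)$ gives one of them, namely $\sum a_i[H_i]\wedge\omega^{n-1}$, \cite{B2}.
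\end{ex}

For the local case we need a substitute for the monotonicity of masses. The following argument is adapted from the proof of that result in \cite{LN}.

\begin{lma}\label{bounded}
Let $v'\leq v\leq v'+C$ be psh functions on $\Omega$ that agree outside a compact subset $K$ of an open set $U\Subset\Omega$. Then $\NP(v)(U)\leq\NP(v')(U)$.
\end{lma}

\begin{proof}
We may assume that $v\leq0$ on $U$. There the psh functions $v_\epsilon=\max(v',v+\epsilon v')$ increase to $v$ as $\epsilon\downarrow0$. We have $v_\epsilon=v'$ outside $K$ and on the open set $O=\{v'<-C/\epsilon\}$. Let $t>C/\epsilon$. The measures $\MA(\max(v_\epsilon,-t))$ and $\MA(\max(v',-t))$ agree on $O$, and by \eqref{stokes} they have the same mass on $K$. So they have the same mass on $K\setminus O$, where they equal $\NP(v_\epsilon)$ and $\NP(v')$, respectively. On the rest of $U$ these two non-pluripolar measures agree. Hence $\NP(v_\epsilon)(U)=\NP(v')(U)$, and Lemma~\ref{semi}(a) concludes the proof.
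\end{proof}

\begin{proof}[Proof of Theorem~\ref{epsilon}]
A function with analytic singularities belongs to $\D$ exactly where its singularities are isolated, see \cite{Dem,AWW}. Thus $Z(u)=Z$. By \cite[Theorem~1.1]{ABW}, $\M(u)\neq\emptyset$, so $m_u$ is finite on compact sets. In particular $\NP(u)$ is a Radon measure, and it has no atoms.

Let $U\Subset\Omega'\Subset\Omega$ be open sets. Take a principalization $\pi\colon X'\to\Omega'$ of $\J$, and let $E_i$ be the prime components of the divisor of $\pi^*\J$. Let $\Sigma$ be the discrete subset of $\Omega'$ formed by those images $\pi(E_i)$ that are points. The other images are positive-dimensional analytic subsets of $\Omega'$, and hence they are not compact.

Let $v$ be a filling of $u$ in $U$. It agrees with $u$ near some point of each non-compact $\pi(E_i)$. By Siu's theorem, $\pi^*v$ has the same generic Lelong number as $\pi^*u$ along these $E_i$. In view of \eqref{analytic}, $v-u$ is therefore locally bounded from above in $\Omega'\setminus\Sigma$. Choose disjoint small balls $B_x\subset U$ around the finitely many points $x\in\Sigma\cap U$. For large $C$, the function $v'=\max(u,v-C)$ is a filling in $\bigcup B_x$, and $v'\leq v\leq v'+C$. By Lemma~\ref{bounded},
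\[
\NP(v)(U)\leq\NP(v')(U)\leq\NP(u)(U)+\sum_{x\in\Sigma\cap U}m_u(B_x).
\]
Shrinking the balls and taking the supremum over $v$, we get
\[
m_u(U)\leq\NP(u)(U)+\sum_{x\in\Sigma\cap U}e_x .
\]
It follows that $e_x=0$ for $x\in\Omega'\setminus\Sigma$, and that the Radon measure $\mu_0=\NP(u)+\sum e_x\delta_x$ satisfies $\mu_0(K)\geq m_u(K)$ for all compact $K$. Conversely, a measure that satisfies (i) in Theorem~\ref{local} dominates $\NP(u)$, since $u$ is a filling of itself, and it has mass at least $e_x$ at $x$. Thus (i) is equivalent to $\mu\geq\mu_0$.

In $\Omega\setminus Z$, the measure $(dd^cu)^n$ equals $\NP(u)$ plus atoms at the isolated singularities of $u$. Near such a point $x$, the fillings obtained by truncating $u$ show that $e_x\geq(dd^cu)^n(\{x\})$. The opposite inequality follows from Proposition~\ref{necessary}, as $\M(u)\neq\emptyset$. Hence (ii) says that $\mu=\mu_0$ outside $Z$, and the description of $\M(u)$ follows from Theorem~\ref{local}.

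\smallskip

Finally, let $u=\log|f|^2$, where $f$ is a tuple of polynomials of degree at most $d\geq1$. Homogenizing, we view $f$ as a tuple of sections of $L=\Ok(d)$ on $\Pn^n$, and we let $\J$ denote the ideal sheaf on $\Pn^n$ that they generate. The function $\ph=u-d\log(1+|z|^2)$ extends to an $\omega$-psh function on $\Pn^n$, where $\omega$ is $d$ times the Fubini-Study form. The fillings of $u$ and of $\ph$ near $x$ correspond to each other. Let $\pi\colon X'\to\Pn^n$ be a projective principalization of $\J$, with divisor $D$. By \eqref{split} and \eqref{volformula},
\[
e_x=\vol(\pi^*L-D_{\{x\}})-\vol(\pi^*L-D).
\]
The volume of a line bundle $M$ equals $\lim n!\,h^0(kM)/k^n$, \cite{Bo}. We have $\pi_*\Ok(-kD)=\overline{\J^k}$, while $\pi_*\Ok(-kD_{\{x\}})$ consists of the functions that lie in $\overline{\J^k}$ away from $x$. The quotient of these two sheaves is thus the skyscraper sheaf $H^0_{\mathfrak m}(\Ok_x/\overline{\J_x^k})$. Its dimension differs from
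\[
h^0\big(k(\pi^*L-D_{\{x\}})\big)-h^0\big(k(\pi^*L-D)\big)
\]
by at most $h^1(\Pn^n,\overline{\J^k}\otimes L^k)$. By the Leray spectral sequence this is at most $h^1(X',k(\pi^*L-D))$, which is $O(k^{n-1})$ because $\pi^*L-D$ is nef, \cite[Theorem~1.4.40]{Laz}. This proves \eqref{epsformula}.
\end{proof}

\begin{ex}
Let $u=\log(|z_1|^2|z|^2)$ on the unit ball of $\C^2$, so that $\J_0=z_1\mathfrak m$. Then $\NP(u)=0$, and \eqref{epsformula} gives $e_0=1$ and $e_x=0$ for $x\neq0$. The limits are therefore the measures $\delta_0+\nu$, with $\nu$ any Radon measure on the disc $\{z_1=0\}$. The generalized product of \cite{AW} is $2\delta_0$.
\end{ex}

\begin{thebibliography}{CHST}

\bibitem[ABW]{ABW} M. Andersson, Z. B\l ocki, and E. Wulcan, \emph{On a Monge-Amp\`ere operator for plurisubharmonic functions with analytic singularities}, Indiana Univ. Math. J. \textbf{68} (2019).

\bibitem[AWW]{AWW} M. Andersson, D. Witt Nystr\"om, and E. Wulcan, \emph{Non-pluripolar energy and the complex Monge-Amp\`ere operator}, J. Reine Angew. Math. \textbf{792} (2022).

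\bibitem[AW]{AW} M. Andersson and E. Wulcan, \emph{Green functions, Segre numbers, and King's formula}, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[Be]{Be} E. Bedford, \emph{Survey of pluri-potential theory}, Several complex variables (Stockholm, 1987/1988), Math. Notes 38, Princeton Univ. Press, 1993.

\bibitem[BT1]{BT1} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. \textbf{37} (1976).

\bibitem[BT2]{BT2} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem[BT3]{BT3} E. Bedford and B. A. Taylor, \emph{Fine topology, \v Silov boundary, and $(dd^c)^n$}, J. Funct. Anal. \textbf{72} (1987).

\bibitem[B1]{B1} Z. B\l ocki, \emph{The domain of definition of the complex Monge-Amp\`ere operator}, Amer. J. Math. \textbf{128} (2006).

\bibitem[B2]{B2} Z. B\l ocki, \emph{On the complex Monge-Amp\`ere operator for quasi-plurisubharmonic functions with analytic singularities}, Bull. Lond. Math. Soc. \textbf{51} (2019).

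\bibitem[BK]{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem[Bo]{Bo} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, and A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. \textbf{205} (2010).

\bibitem[C1]{C1} U. Cegrell, \emph{Sums of continuous plurisubharmonic functions and the complex Monge-Amp\`ere operator in $\C^n$}, Math. Z. \textbf{193} (1986).

\bibitem[C2]{C2} U. Cegrell, \emph{The general definition of the complex Monge-Amp\`ere operator}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[CHST]{CHST} S. D. Cutkosky, H. T. H\`a, H. Srinivasan, and E. Theodorescu, \emph{Asymptotic behavior of the length of local cohomology}, Canad. J. Math. \textbf{57} (2005).

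\bibitem[DDL]{DDL} T. Darvas, E. Di Nezza, and C. H. Lu, \emph{The metric geometry of singularity types}, J. Reine Angew. Math. \textbf{771} (2021).

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Monge-Amp\`ere operators, Lelong numbers and intersection theory}, Complex analysis and geometry, Plenum, New York, 1993.

\bibitem[DGZ]{DGZ} S. Dinew, V. Guedj, and A. Zeriahi, \emph{Open problems in pluripotential theory}, Complex Var. Elliptic Equ. \textbf{61} (2016).

\bibitem[F]{F} M. Fulger, \emph{Local volumes of Cartier divisors over normal algebraic varieties}, Ann. Inst. Fourier \textbf{63} (2013).

\bibitem[GLZ]{GLZ} V. Guedj, C. H. Lu, and A. Zeriahi, \emph{Plurisubharmonic envelopes and supersolutions}, J. Differential Geom. \textbf{113} (2019).

\bibitem[LRSW]{LRSW} R. L\"ark\"ang, H. Raufi, M. Sera, and E. Wulcan, \emph{Chern forms of hermitian metrics with analytic singularities on vector bundles}, Indiana Univ. Math. J. \textbf{71} (2022).

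\bibitem[LSW]{LSW} R. L\"ark\"ang, M. Sera, and E. Wulcan, \emph{On a mixed Monge-Amp\`ere operator for quasiplurisubharmonic functions with analytic singularities}, Bull. Lond. Math. Soc. \textbf{52} (2020).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, Berlin, 2004.

\bibitem[LN]{LN} C. H. Lu and V.-D. Nguyen, \emph{Complex Hessian equations with prescribed singularity on compact K\"ahler manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{23} (2022).

\bibitem[Q]{Q} X. Qin, \emph{Prescribed limits and cluster sets of complex Monge-Amp\`ere measures}, arXiv:2609.06568.

\bibitem[Sa]{Sa} A. Sadullaev, \emph{Plurisubharmonic measures and capacities on complex manifolds}, Russian Math. Surveys \textbf{36} (1981).

\bibitem[Sh]{Sh} L. S. Shapley, \emph{Cores of convex games}, Internat. J. Game Theory \textbf{1} (1971).

\bibitem[UV]{UV} B. Ulrich and J. Validashti, \emph{Numerical criteria for integral dependence}, Math. Proc. Cambridge Philos. Soc. \textbf{151} (2011).

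\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge-Amp\`ere masses}, Indiana Univ. Math. J. \textbf{68} (2019).

\end{thebibliography}

\end{document}
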